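# Smoothed Gaussian Mixtures with Polynomially Many Components Are Learnable in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract**—Estimating the parameters of a mixture of $K$ Gaussians in $n$ dimensions takes exponentially many samples in the worst case. Ge, Huang, and Kakade showed that polynomial time suffices if the parameters are slightly perturbed at random and $n=\Omega(K^2)$. They conjectured that $n\ge K^\gamma$ may be enough for any fixed $\gamma>0$. We prove this conjecture, and we need far less randomness than their model provides. It suffices to perturb only the means, only one row of each covariance matrix, or only the diagonal of each covariance matrix. The other parameters can be chosen by an adversary, and the covariance matrices can be singular. The method comes from pilot decontamination in Massive MIMO: multiplying a common vector by the covariance matrices gives each component its own signature, and zero-forcing removes the other components. The algorithm uses only sample moments and linear algebra.

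**Index Terms**—Gaussian mixtures, smoothed analysis, method of moments, covariance matrices, zero-forcing.

## I. Introduction

A Gaussian mixture generates each sample from one of $K$ Gaussian distributions on $\mathbb R^n$, without revealing which. The learning problem is to recover the weights, means, and covariance matrices. It is solvable in polynomial time for fixed $K$ [1], [2], but the number of samples must grow exponentially with $K$ in the worst case [1]. Even density estimation faces statistical-query and cryptographic lower bounds [3], [4].

The hard instances are carefully aligned, which raises the question of whether they survive a small random perturbation. Ge, Huang, and Kakade [5] perturbed the means and the off-diagonal covariance entries and obtained a polynomial-time algorithm for $n=\Omega(K^2)$. They conjectured that higher moments reduce the required dimension to $K^{1+\gamma}$, and possibly to $K^\gamma$.

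Other work toward this goal falls into three groups. The first restricts the covariance matrices. Spherical components are treated in [6]. Polynomially many components with perturbed means can be learned if the covariance matrices are diagonal [7], or identical and known [8]. The second group allows general covariance matrices but assumes exact moments. Garg, Kayal, and Saha [9] decompose sums of powers of generic quadratic forms, which covers polynomially many zero-mean components. A noise-tolerant version is given in [10], where the smoothed guarantee rests on conjectured singular value bounds. The third group proves such bounds. The power-sum algorithm of [11] tolerates inverse-polynomial noise for fully random forms, and [12] gives smoothed bounds for matrices arising in that algorithm. These results concern zero-mean components whose covariance matrices are random or perturbed throughout. We know of no polynomial-time algorithm for $K=n^c$, with $c$ arbitrary, in the model of [5].

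This paper gives such an algorithm. The starting point is an idea of Björnson, Hoydis, and Sanguinetti [13]. Wireless users that share a pilot have channel estimates $\mathbf R_k\mathbf a$, where $\mathbf R_k$ is the covariance matrix of user $k$ and $\mathbf a$ is common to all. A slight perturbation of the covariance matrices, even of the diagonals alone, makes these vectors linearly independent, so zero-forcing (ZF) separates the users. In a mixture, reweighting the samples by $e^{\mathbf a^\top\mathbf x}$ shifts the $k$th mean by the same vector $\mathbf R_k\mathbf a$. We extend ZF to polynomial combiners, which can reject $n^c$ components, and we show how to find combiners without knowing the parameters.

Several other ingredients have precedents. Exponential reweighting is used in source separation [14], [15], and multilinear moments are used in [5]. Restricting derivatives to a few variables, so that the components span a direct sum, is due to [9]. Our eigenvalue step is in the style of ESPRIT [16]. The new parts are the combiner constructions behind Theorem 1 and the subspace estimator behind Theorem 2.

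Section II explains the idea with two components, Section III treats the general case, and Section IV concludes. The main proofs are in the appendices.

*Notation:* For a set $S$, we write $x^S=\prod_{u\in S}x_u$ and $\partial^S=\prod_{u\in S}\partial_u$. A polynomial is multilinear if it is a combination of such monomials. Polynomials are identified with their coefficient vectors, with Euclidean norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. For matrices, $\|\cdot\|$ is the spectral norm, $\|\cdot\|_F$ the Frobenius norm, and $\dagger$ the pseudoinverse.

## II. Separation in a Two-Component Scenario

We observe independent samples of
$$\mathbf X\sim\sum_{k=1}^K w_k\,\mathcal N(\boldsymbol\mu_k,\mathbf R_k).$$
We first describe the reweighting for any $K$ and then take $K=2$.

### A. Reweighting by a Common Vector

**Lemma 1.** *If $\mathbf G\sim\mathcal N(\boldsymbol\mu,\mathbf R)$, then for every vector $\mathbf a$ and polynomial $h$,*
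$$\mathbb E\{e^{\mathbf a^\top\mathbf G}h(\mathbf G)\}=e^{\mathbf a^\top\boldsymbol\mu+\mathbf a^\top\mathbf R\mathbf a/2}\,\mathbb E\{h(\mathbf G+\mathbf R\mathbf a)\}.$$

*Proof:* Write $\mathbf G=\boldsymbol\mu+\mathbf R^{1/2}\mathbf z$ with $\mathbf z$ standard Gaussian, and complete the square in the density of $\mathbf z$. ∎

For a fixed $\mathbf a$, sample averages therefore estimate
$$L(h)\triangleq\mathbb E\{e^{\mathbf a^\top\mathbf X}h(\mathbf X)\}=\sum_{k=1}^K\pi_k\,\mathbb E_k\{h\}. \tag{1}$$
Here $\mathbb E_k$ is expectation under $\mathcal N(\boldsymbol\nu_k,\mathbf R_k)$, and
$$\boldsymbol\nu_k=\boldsymbol\mu_k+\mathbf R_k\mathbf a,\qquad \pi_k=w_k\,e^{\mathbf a^\top\boldsymbol\mu_k+\mathbf a^\top\mathbf R_k\mathbf a/2}. \tag{2}$$
We call $\boldsymbol\nu_k$ the *signature* of component $k$.

### B. Linear Zero-Forcing

Let $K=2$ and $\boldsymbol\mu_1=\boldsymbol\mu_2=\mathbf 0$, and let $\mathbf e_1$ be the first unit vector. Suppose that $\mathbf R_1\mathbf a$ is outside the span of $\mathbf R_2\mathbf a$, $\mathbf R_1\mathbf e_1$, and $\mathbf R_2\mathbf e_1$. Choose $\mathbf v$ orthogonal to these three vectors, with $\mathbf v^\top\mathbf R_1\mathbf a=1$. Under either component, $\mathbf v^\top\mathbf X$ is independent of $X_1$. Hence, for every univariate polynomial $h$,
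$$L\big(\mathbf v^\top\mathbf x\;h(x_1)\big)=\pi_1\mathbb E_1\{h(X_1)\},$$
and the second component has been removed. For $\mathbf R_1=\mathrm{diag}(\xi_1,\dots,\xi_n)$, $\mathbf R_2=\mathbf I$, and $\mathbf a=\mathbf 1/\sqrt n$, the condition holds unless $\xi_2=\dots=\xi_n$.

Two obstacles remain. A linear combiner can null fewer than $n$ independent vectors, and $\mathbf v$ depends on the parameters that we want to learn. The next section removes both.

## III. Learning with Polynomially Many Components

Fix an integer $c\ge1$. The learner knows $K$, numbers $w,\rho\in(0,1]$, a vector $\mathbf a$ with $\|\mathbf a\|\le1$, and a set $\mathcal W$ of $M$ coordinates. We require $K\le M^c$ and $M\ge M_0(c)$, for a sufficiently large constant $M_0(c)$.

**Assumption 1.** For all $k$, we have $w_k\ge w$, $\|\boldsymbol\mu_k\|\le1$, and $\mathbf 0\preceq\mathbf R_k\preceq\mathbf I$.

**Assumption 2.** The parameters are random. Given the off-diagonal entries $\{[\mathbf R_k]_{uv}: k\le K,\ u\ne v\in\mathcal W\}$, the $KM$ variables $\{\nu_{ku}:k\le K,\ u\in\mathcal W\}$ are independent and have densities at most $1/\rho$.

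The first assumption fixes the scale. The second says that the signatures carry a little randomness. Everything else may depend on that randomness in any way. Section III-C gives three examples.

Let $\eta\in(0,1)$ be the permitted failure probability and put $\Lambda=2n/(\rho w\eta)$. We write $x\lesssim y$ if $x\le\Lambda^Cy$ for a constant $C$ that depends only on $c$.

### A. Polynomial Zero-Forcing

Split $\mathcal W=\mathcal A\cup\mathcal B$ with $|\mathcal B|=\ell=\lfloor\sqrt M\rfloor$, and number the coordinates so that $1\in\mathcal B$. We use the degrees
$$m=2c+1,\qquad d=m+2,\qquad r=2c+d+1,\qquad D=r+d.$$
Let $\mathcal F$ be the space of multilinear polynomials of degree at most $m$ in $(x_u)_{u\in\mathcal A}$.

Moments of the coordinates in $\mathcal B$ are stored in the commutative algebra $\mathcal S$ with basis $\{s^S:S\subseteq\mathcal B,\ |S|\le D\}$. Multiplication is that of polynomials, except that monomials containing a square or having degree above $D$ are discarded. Let $\mathcal S_q$ be the subspace of elements of degree at most $q$. For a polynomial $h$, define
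$$Z_kh=\sum_{S\subseteq\mathcal B,\ |S|\le D}\mathbb E_k\{h(\mathbf X)X^S\}\,s^S,\qquad b_k=Z_k1.$$
The vector $b_k$ has constant coefficient $1$.

**Lemma 2.** *We have $b_k=\exp(\theta_k)$ in $\mathcal S$, where*
$$\theta_k=\sum_{u\in\mathcal B}\nu_{ku}s_u+\sum_{u<v\in\mathcal B}[\mathbf R_k]_{uv}s_us_v .$$
*If $h$ has degree $q$, then $Z_kh=b_k\,p_{k,h}$. Here $p_{k,h}\in\mathcal S_q$ is the image of the polynomial $\mathbf s\mapsto\mathbb E_k\{h(\mathbf X+\mathbf R_k\mathbf s)\}$, with $\mathbf s$ supported on $\mathcal B$.*

*Proof:* The coefficient of $s^S$ in $\mathbb E_k\{h(\mathbf X)e^{\mathbf s^\top\mathbf X}\}$ is $\mathbb E_k\{h(\mathbf X)X^S\}$. Apply Lemma 1 with $\mathbf s$ in place of $\mathbf a$, and note that the map from power series to $\mathcal S$ preserves products. ∎

Our first main result shows that ZF is possible and stable.

**Theorem 1.** *Under Assumption 2, there is an event of probability at least $1-\eta/2$ on which Assumption 1 implies the following.*

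1. *There are combiners $f_1,\dots,f_K\in\mathcal F$ with $\|f_k\|\lesssim1$, $Z_kf_k=b_k$, and $Z_jf_k=0$ for $j\ne k$.*
2. *For all $p_1,\dots,p_K\in\mathcal S_d$, we have $\max_k\|p_k\|\lesssim\big\|\sum_kb_kp_k\big\|$.*
3. *For $j\ne k$, we have $|\nu_{j1}-\nu_{k1}|\gtrsim1$.*

*Proof:* See Appendix B. ∎

### B. Blind Estimation

The combiners $f_k$ are unknown, and the algorithm never computes them. It uses linear relations among the moments whose existence they guarantee.

Define $\vartheta s^S=|S|s^S$. This operator obeys the product rule on $\mathcal S$, so
$$\vartheta b_k=\gamma_kb_k,\qquad \gamma_k\triangleq\vartheta\theta_k\in\mathcal S_2 . \tag{3}$$
Consider a linear map $Y:\mathcal F\to\mathcal S$ and a tuple $P=(f_*,(f_T)_{T\subseteq\mathcal B,|T|\le2})$ of elements of $\mathcal F$. Define
$$\Psi(Y)P=\vartheta(Yf_*)+\sum_{|T|\le2}s^T(Yf_T).$$
The matrix $\Psi(Y)$ depends linearly on $Y$ and contains $Y$ as a block. For a matrix $\mathbf U$ with $K$ columns in $\mathcal S$, let
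$$\Phi(\mathbf U)=[\,s^T\mathbf U\,]_{|T|\le2}$$
be the block row obtained by multiplying all columns by each $s^T$. Finally, let $Z=\sum_k\pi_kZ_k$, restricted to $\mathcal F$. By (1), the entries of $Z$ are values of $L$.

The algorithm has a regularization parameter $\delta>0$ and four steps.

*Step 1 (Moments).* Estimate $L$ by sample averages on all monomials of degree at most $D+m=8c+8$. This gives $\hat L$ and $\hat Z$.

*Step 2 (Signal subspace).* Form
$$\mathbf W=\big(\Psi(\hat Z)^\top\Psi(\hat Z)+\delta^2\mathbf I\big)^{-1/2},\qquad Q(Y)=\|\Psi(Y)\mathbf W\|_F^2 .$$
Let $\mathbf Q$ be the matrix of the positive definite quadratic form $Q$, and let $\mathbf J$ be the matrix of the evaluation map $Y\mapsto Y1$. Let $\hat{\mathbf U}$ contain orthonormal eigenvectors for the $K$ largest eigenvalues of $\boldsymbol\Gamma=\mathbf J\mathbf Q^{-1}\mathbf J^\top$.

*Step 3 (Separation).* Compute $\Phi(\hat{\mathbf U})^\dagger\vartheta\hat{\mathbf U}$, and let $\hat{\mathbf N}$ be its $K\times K$ block indexed by $T=\{1\}$. Multiply each eigenvector of $\hat{\mathbf N}$ by $\hat{\mathbf U}$ and scale the result to have constant coefficient $1$. These vectors are the columns of $\hat{\mathbf B}$.

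*Step 4 (ZF).* Let $\hat g_k$ be the column indexed by $(T,j)=(\emptyset,k)$ in
$$\Phi(\hat{\mathbf B})\big(\Phi(\hat{\mathbf B})^\top\Phi(\hat{\mathbf B})\big)^{-1},$$
read as a multilinear polynomial in $(x_u)_{u\in\mathcal B}$. Set
$$\hat\pi_k=\hat L(\hat g_k),\qquad\hat{\boldsymbol\nu}_k=\frac{\hat L(\hat g_k\mathbf x)}{\hat\pi_k},\qquad\hat{\mathbf R}_k=\frac{\hat L(\hat g_k\mathbf x\mathbf x^\top)}{\hat\pi_k}-\hat{\boldsymbol\nu}_k\hat{\boldsymbol\nu}_k^\top .$$
Solve (2) for $\hat{\boldsymbol\mu}_k$ and $\hat w_k$.

Step 2 looks for the moment arrays $Y$ that satisfy every relation $\Psi(Z)P=0$ satisfied by the mixture. Part 2 of Theorem 1 shows that each component is such an array. Part 1 shows that $Y1$ must then lie in the span of $b_1,\dots,b_K$. This leads to our second main result. Running time counts arithmetic operations, with exponentials and standard matrix decompositions as primitives.

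**Theorem 2.** *There are constants $C_1,C_2,C_3$, depending only on $c$, with the following property. Let $\epsilon\in(0,1)$, set $\delta=\epsilon\Lambda^{-C_1}$, and use $\lceil\Lambda^{C_2}\epsilon^{-2}\rceil$ samples. The algorithm runs in time $\Lambda^{C_3}\epsilon^{-2}$. Under Assumption 2, outside an event of probability at most $\eta$, Assumption 1 implies that after relabeling*
$$|\hat w_k-w_k|+\|\hat{\boldsymbol\mu}_k-\boldsymbol\mu_k\|+\|\hat{\mathbf R}_k-\mathbf R_k\|_F\le\epsilon\qquad\text{for all }k .$$

*Proof:* See Appendix C. ∎

The theorem recovers the parameters in all $n$ coordinates, including those outside $\mathcal W$.

### C. Interpretation and Generality

In each example, an adversary first chooses arbitrary parameters $\boldsymbol\mu_k^0$ and $\mathbf R_k^0$, which are then perturbed at a level $\sigma\le1$.

**Example 1 (Means only).** Add independent $\mathcal N(0,\sigma^2)$ variables to the entries of the means. Assumption 2 holds with $\mathbf a=\mathbf 0$, $M=n$, and $\rho=\sigma$. It still holds if the off-diagonal covariance entries are perturbed independently and the adversary picks the diagonals afterward. This is the model of [5].

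**Example 2 (One row only).** Keep the means fixed, for instance at zero. Add independent $\mathcal N(0,\sigma^2)$ variables to the entries $[\mathbf R_k]_{un}=[\mathbf R_k]_{nu}$ for $u<n$. With $\mathbf a=\mathbf e_n$, we have $\nu_{ku}=\mu_{ku}+[\mathbf R_k]_{un}$. Assumption 2 holds with $\mathcal W=\{1,\dots,n-1\}$ and $\rho=\sigma$. Again, the other off-diagonal entries may be perturbed independently and the diagonals chosen afterward. This includes the zero-mean case of [5].

**Example 3 (Diagonals only).** Keep the means fixed and let $\mathbf R_k=\mathbf R_k^0+\mathrm{diag}(\xi_{k1},\dots,\xi_{kn})$, with independent $\xi_{ku}$ uniform on $[0,\sigma]$. With $\mathbf a=\mathbf 1/\sqrt n$, the variable $\nu_{ku}$ is a constant plus $\xi_{ku}/\sqrt n$. Assumption 2 holds with $M=n$ and $\rho=\sigma/\sqrt n$. This is the counterpart of the gain variations over an antenna array considered in [13].

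Suppose the means and covariance matrices have norms at most a known $\beta\ge1$. Dividing the samples by $\beta$ gives the scale of Assumption 1 and reduces $\rho$ by at most a factor $\beta^2$ in each example. Taking $c=\lceil1/\gamma\rceil+1$ in Theorem 2 therefore proves the conjecture of [5].

**Corollary 1.** *Fix $\gamma>0$, and let $n\ge K^\gamma$ be sufficiently large. In each of Examples 1–3, the parameters can be learned to accuracy $\epsilon$ with time and samples polynomial in $n,\beta,1/\sigma,1/w,1/\eta$, and $1/\epsilon$. The probability that the perturbed mixture is valid and obeys the norm bounds, yet the algorithm fails, is at most $\eta$.*

**Remark 1 (Amount of randomness).** The set $\mathcal W$ needs only about $K^{1/c}$ coordinates, however large $n$ is. It is thus enough to perturb that many known entries per component, out of order $n^2$.

**Remark 2 (Moment order).** In Example 1 with $K=n^c$, the $n^{c+1}$ mean coordinates outnumber the moments of degree at most $c$. Those moments cannot determine generic means. The order $8c+8$ is therefore within a constant factor of the smallest possible.

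## IV. Conclusions and Practical Implications

A smoothed mixture of $n^c$ Gaussians with unrestricted covariance matrices can be learned in polynomial time for every fixed $c$. The known worst-case obstacles disappear once each signature $\boldsymbol\mu_k+\mathbf R_k\mathbf a$ contains an inverse-polynomial amount of randomness. That randomness can come from the means or from a small part of the covariance matrices.

The result is a complexity guarantee. The exponents grow with $c$, we have not optimized them, and we report no simulations. We assume that $K$ is known, and we do not treat numbers of components that are superpolynomial in $n$. For applications, the result shows that distinct covariance matrices can suffice to separate sources even when the means coincide and the sources far outnumber the sensors.

## Appendix A – Useful Results

The first lemma is an elementary relative of the Carbery–Wright inequality [17].

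**Lemma 3.** *Let $\mathbf z$ have independent entries with densities at most $1/\rho$. Let $\phi$ be multilinear of degree $q$, with some degree-$q$ coefficient of modulus at least $1$. Then $\Pr\{|\phi(\mathbf z)|<t^q\}\le2qt/\rho$ for all $t>0$.*

*Proof:* The case $q=0$ is trivial. Otherwise, pick a variable $z_u$ in the specified monomial and write $\phi=z_u\phi_1+\phi_0$, where $\phi_0,\phi_1$ do not involve $z_u$. By induction, $|\phi_1|\ge t^{q-1}$ except with probability $2(q-1)t/\rho$. Given other variables for which this holds, $|\phi|<t^q$ confines $z_u$ to an interval of length at most $2t$. ∎

**Lemma 4** ([18, Ch. III]). *If $\boldsymbol\Phi$ has full column rank, smallest singular value at least $\sigma$, and $\|\mathbf E\|\le\sigma/2$, then $\|(\boldsymbol\Phi+\mathbf E)^\dagger-\boldsymbol\Phi^\dagger\|\le4\|\mathbf E\|/\sigma^2$.*

**Lemma 5.** *Let $\mathbf C$ be real and diagonal, with diagonal entries at least $\Delta$ apart. Let $\mathbf E$ be real with $\|\mathbf E\|\le\Delta/4$. For each $k$, the matrix $\mathbf C+\mathbf E$ has exactly one eigenvalue within $\|\mathbf E\|$ of $C_{kk}$. It is real, and its unit eigenvector $\mathbf y$ satisfies $\|\mathbf y-y_k\mathbf e_k\|\le2\|\mathbf E\|/\Delta$.*

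*Proof:* For $\tau\in[0,1]$, every eigenvalue of $\mathbf C+\tau\mathbf E$ lies in one of the disjoint discs of radius $\|\mathbf E\|$ around the $C_{kk}$. By continuity, each disc contains exactly one. It is real because nonreal eigenvalues come in conjugate pairs. Finally, $(\mathbf C-\lambda\mathbf I)\mathbf y=-\mathbf E\mathbf y$ and $|C_{jj}-\lambda|\ge\Delta/2$ for $j\ne k$. ∎

## Appendix B – Proof of Theorem 1

On multilinear polynomials in the coordinates $\mathcal W$, define
$$H_k=\exp\Big(\sum_{u<v\in\mathcal W}[\mathbf R_k]_{uv}\partial_u\partial_v\Big).$$
The series is finite, and changing the sign of the exponent gives $H_k^{-1}$. Both operators commute with derivatives, introduce no new variables, and do not raise the degree. Since $\partial_u^2$ annihilates multilinear polynomials, $(H_kf)(\mathbf x)$ is the mean of $f$ under $\mathcal N(\mathbf x,\mathbf R_k)$. Consequently,
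$$p_{k,f}(\mathbf s)=(H_kf)(\boldsymbol\nu_k+\mathbf R_k\mathbf s),\qquad f\in\mathcal F. \tag{4}$$
Also, for multilinear $g$ of degree at most $D$ in the coordinates $\mathcal B$,
$$\langle g,s^Tb_k\rangle=\sum_{S\supseteq T}g_S\,\mathbb E_k\{X^{S\setminus T}\}=(\partial^TH_kg)(\boldsymbol\nu_k). \tag{5}$$

The right-hand sides of (4) and (5) involve only the signatures and off-diagonal covariance entries within $\mathcal W$. For (4), this uses $\mathcal A\cap\mathcal B=\emptyset$. They make sense whether or not Assumption 1 holds, and we use them to define the linear systems below. Condition on the off-diagonal entries throughout.

*Polynomials on $\mathcal A$.* For each $k$, seek a homogeneous multilinear $\phi_k$ of degree $m$ in the coordinates $\mathcal A$ such that
$$\sum_{u\in\mathcal A}[\mathbf R_k]_{uv}\,\partial_u\phi_k=0\quad(v\in\mathcal B),\qquad p_{j,H_k^{-1}\phi_k}=0\quad(j\ne k). \tag{6}$$
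The number of homogeneous linear equations is at most
$$\ell\binom{M-\ell}{m-1}+K(\ell+1)^m=O(M^{m-1/2}),$$
because $c+m/2=m-1/2$. The number of unknowns is $\binom{M-\ell}{m}=\Theta(M^m)$. Hence, a nonzero solution exists for $M\ge M_0(c)$.

*Polynomials on $\mathcal B$.* For each $k$ and $T\subseteq\mathcal B$ with $|T|\le d$, seek a homogeneous multilinear $\psi_{k,T}$ of degree $r$ in the coordinates $\mathcal B\setminus T$ such that
$$\big\langle H_k^{-1}(\psi_{k,T}\,x^{V}),\,s^{S}b_j\big\rangle=0\qquad(V\subseteq T,\ |S|\le d,\ j\ne k). \tag{7}$$
The first argument is multilinear of degree at most $r+d=D$. There are at most $2^dK(\ell+1)^d=O(M^{(r-1)/2})$ equations and at least $\binom{\ell-d}{r}=\Theta(M^{r/2})$ unknowns. Again, a nonzero solution exists.

*The good event.* Select the solutions by a fixed Gaussian elimination rule, and scale each to have largest coefficient of modulus $1$. The systems (6) and (7) do not involve $\boldsymbol\nu_k$. By Assumption 2, the entries of $\boldsymbol\nu_k$ in $\mathcal W$ are therefore independent of $\phi_k$ and $\psi_{k,T}$.

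Put $n_*=K+K(\ell+1)^d+K^2$ and $t=\rho\eta/(4rn_*)$, so that $t\gtrsim1$. Lemma 3 and a union bound show that, with probability at least $1-\eta/2$,
$$|\phi_k(\boldsymbol\nu_k)|\ge t^m,\qquad|\psi_{k,T}(\boldsymbol\nu_k)|\ge t^r,\qquad|\nu_{j1}-\nu_{k1}|\ge t \tag{8}$$
for all $k$, $T$, and $j\ne k$. This proves Part 3. Now suppose that (8) and Assumption 1 hold. Then $\|\boldsymbol\nu_k\|\le2$, and $H_k^{\pm1}$ have norms $\lesssim1$ on polynomials of degree at most $D$.

*Part 1.* Let $f_k=H_k^{-1}\phi_k/\phi_k(\boldsymbol\nu_k)$, so $\|f_k\|\lesssim1$. The first condition in (6) says that $\phi_k$ is constant along the columns of $\mathbf R_k$ indexed by $\mathcal B$. Thus (4) gives $p_{k,f_k}=1$. The second condition gives $p_{j,f_k}=0$ for $j\ne k$. Lemma 2 completes this part.

*Part 2.* Let $y=\sum_jb_jp_j$, where $p_j=\sum_{|S|\le d}p_{j,S}s^S$. Define
$$g_{k,T}=H_k^{-1}\Big(\psi_{k,T}\prod_{u\in T}(x_u-\nu_{ku})\Big),$$
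which has norm $\lesssim1$. Expanding the product and using (7), we get $\langle g_{k,T},b_jp_j\rangle=0$ for $j\ne k$.

For $j=k$, use (5). The derivative $\partial^S$ of $\psi_{k,T}\prod_{u\in T}(x_u-\nu_{ku})$ vanishes at $\boldsymbol\nu_k$ unless $S\supseteq T$. In that case, it equals $(\partial^{S\setminus T}\psi_{k,T})(\boldsymbol\nu_k)$. Hence,
$$\langle g_{k,T},y\rangle=\psi_{k,T}(\boldsymbol\nu_k)\,p_{k,T}+\sum_{S\supsetneq T,\ |S|\le d}(\partial^{S\setminus T}\psi_{k,T})(\boldsymbol\nu_k)\,p_{k,S}.$$
Together with (8), this yields
$$|p_{k,T}|\lesssim\|y\|+\max_{|S|>|T|}|p_{k,S}|,$$
where the maximum is zero if $|T|=d$. Descending induction on $|T|$ takes $d+1$ steps, a number that depends only on $c$. It gives $\|p_k\|\lesssim\|y\|$. ∎

## Appendix C – Proof of Theorem 2

Suppose that Assumption 1 and the conclusions of Theorem 1 hold. All spaces used by the algorithm have dimension $\lesssim1$. Moreover, $w/e\le\pi_k\le e^{3/2}$, $\|b_k\|+\|\gamma_k\|\lesssim1$, and $\|pq\|\lesssim\|p\|\|q\|$ in $\mathcal S$. No constant hidden in $\lesssim$ below depends on $\delta$. We take $C_1$ large enough that the finitely many smallness conditions on $\delta$ are met.

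*Step 1.* Let $h$ be a monomial of degree at most $8c+8$. By the Cauchy–Schwarz inequality, $\mathbb E\{e^{2\mathbf a^\top\mathbf X}h(\mathbf X)^2\}$ is bounded by a constant depending on $c$. Choose $C_2$ large given $C_1$. Chebyshev's inequality and a union bound then show that, with probability at least $1-\eta/2$, every moment error is at most $\delta$ and
$$\|\Psi(\hat Z)-\Psi(Z)\|\le\delta. \tag{9}$$
The rest of the proof is deterministic.

*Step 2.* Let $\mathbf B=[b_1\cdots b_K]$, and let $\mathcal U$ be its column space. By Theorem 1(2), both $\mathbf B$ and $\Phi(\mathbf B)$ have full column rank and smallest singular value $\gtrsim1$. Consider the ellipsoid
$$\mathcal E=\{Y1:Q(Y)\le1\}=\{\boldsymbol\Gamma^{1/2}\mathbf z:\|\mathbf z\|\le1\}.$$

We first show that $\mathcal E$ contains a ball of $\mathcal U$. By Lemma 2 and (3), $\Psi(Z_k)P=b_kq_k$, where
$$q_k=(\gamma_k+\vartheta)\,p_{k,f_*}+\sum_{|T|\le2}s^Tp_{k,f_T}\in\mathcal S_{m+2}=\mathcal S_d .$$
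Since $\Psi(Z)P=\sum_jb_j\pi_jq_j$, Theorem 1(2) gives
$$\|\Psi(Z_k)P\|\lesssim\|\Psi(Z)P\|\qquad\text{for all }P.$$
By (9) and the definition of $\mathbf W$,
$$\|\Psi(Z)\mathbf W\|\le\|\Psi(\hat Z)\mathbf W\|+\delta\|\mathbf W\|\le2.$$
Therefore $Q(Z_k)\lesssim1$. As $Z_k1=b_k$, the ellipsoid contains $\pm\kappa b_k$ for all $k$, with $\kappa\gtrsim1$. By convexity and the conditioning of $\mathbf B$, it contains a centered ball of $\mathcal U$ with radius $\gtrsim1$. The $K$th largest eigenvalue of $\boldsymbol\Gamma^{1/2}$ is thus $\gtrsim1$.

We next show that $\mathcal E$ lies close to $\mathcal U$. Let $Q(Y)\le1$. If $\Psi(Z)P=0$, then (9) gives
$$\|\Psi(Y)P\|\le\|\mathbf W^{-1}P\|=\big(\|\Psi(\hat Z)P\|^2+\delta^2\|P\|^2\big)^{1/2}\le\sqrt2\,\delta\|P\|. \tag{10}$$
We apply this to $K+1$ tuples of norm $\lesssim1$, built from the combiners of Theorem 1(1):

- $P_0$ has $f_\emptyset=1-\sum_kf_k$ and all other entries zero.
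- $P_k$ has $f_*=f_k$ and $f_T=-\gamma_{k,T}f_k$, where $\gamma_{k,T}$ is the coefficient of $s^T$ in $\gamma_k$.

We have $Zf_k=\pi_kb_k$ and $Z1=\sum_k\pi_kb_k$. With (3), this shows that all these tuples lie in the kernel of $\Psi(Z)$. Writing $u_k=Yf_k$, we obtain from (10)
$$\Big\|Y1-\sum_ku_k\Big\|\lesssim\delta,\qquad\|(\vartheta-\gamma_k)u_k\|\lesssim\delta. \tag{11}$$
Let $\lambda_k$ be the constant coefficient of $u_k$. Put $v=u_k-\lambda_kb_k$ and $z=(\vartheta-\gamma_k)v=(\vartheta-\gamma_k)u_k$. Denote homogeneous parts by superscripts. Then $v^{(0)}=0$, and with $v^{(-1)}=0$,
$$q\,v^{(q)}=z^{(q)}+\gamma_k^{(1)}v^{(q-1)}+\gamma_k^{(2)}v^{(q-2)},\qquad 1\le q\le D.$$
This recursion has $D$ steps, so $\|v\|\lesssim\delta$. By (11), $Y1$ is within distance $\lesssim\delta$ of $\mathcal U$.

Let $\boldsymbol\Pi$ be the orthogonal projector onto $\mathcal U$. We have shown that $\|(\mathbf I-\boldsymbol\Pi)\boldsymbol\Gamma^{1/2}\|\lesssim\delta$. The columns of $\hat{\mathbf U}$ are eigenvectors of $\boldsymbol\Gamma^{1/2}$ with eigenvalues $\gtrsim1$. Hence,
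$$\|\hat{\mathbf U}-\mathbf U\|\lesssim\delta,\qquad\mathbf U\triangleq\boldsymbol\Pi\hat{\mathbf U}. \tag{12}$$

*Step 3.* By (12), the singular values of $\mathbf U$ lie in $[1/2,1]$. Thus $\mathbf U=\mathbf B\mathbf G$ with $\|\mathbf G\|+\|\mathbf G^{-1}\|\lesssim1$. It follows that $\Phi(\mathbf U)=\Phi(\mathbf B)(\mathbf I\otimes\mathbf G)$ has smallest singular value $\gtrsim1$.

Let $\mathbf C_T=\mathrm{diag}(\gamma_{1,T},\dots,\gamma_{K,T})$. Equation (3) gives
$$\vartheta\mathbf U=\sum_{|T|\le2}s^T\mathbf U\,\mathbf G^{-1}\mathbf C_T\mathbf G .$$
The block of $\Phi(\mathbf U)^\dagger\vartheta\mathbf U$ indexed by $\{1\}$ is therefore $\mathbf G^{-1}\mathbf C\mathbf G$, where $\mathbf C=\mathrm{diag}(\nu_{11},\dots,\nu_{K1})$. By (12) and Lemma 4,
$$\hat{\mathbf N}=\mathbf G^{-1}(\mathbf C+\mathbf E)\mathbf G,\qquad\|\mathbf E\|\lesssim\delta.$$
Theorem 1(3) allows us to apply Lemma 5. After relabeling, the $k$th eigenvector of $\hat{\mathbf N}$ is proportional to $\mathbf G^{-1}\mathbf y$, where $\|\mathbf y-\mathbf e_k\|\lesssim\delta$. Hence, $\|\hat{\mathbf U}\mathbf G^{-1}\mathbf y-b_k\|\lesssim\delta$. Since $b_k$ has constant coefficient $1$, the normalization is stable, and $\|\hat{\mathbf B}-\mathbf B\|\lesssim\delta$.

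*Step 4.* Define $g_k$ like $\hat g_k$, with $\mathbf B$ in place of $\hat{\mathbf B}$. Then $\|g_k\|\lesssim1$, and Lemma 4 gives $\|\hat g_k-g_k\|\lesssim\delta$. By construction, for $|T|\le2$, the product $\langle g_k,s^Tb_j\rangle$ equals $1$ if $(T,j)=(\emptyset,k)$ and $0$ otherwise.

Let $h$ be any polynomial of degree at most two on $\mathbb R^n$. By Lemma 2, $p_{j,h}$ lies in $\mathcal S_2$ and has constant coefficient $\mathbb E_j\{h\}$. Therefore,
$$L(g_kh)=\sum_j\pi_j\langle g_k,b_jp_{j,h}\rangle=\pi_k\mathbb E_k\{h\}.$$
For $h\in\{1,x_u,x_ux_v\}$, the degree of $\hat g_kh$ is at most $D+2\le8c+8$. Step 1 then gives $|\hat L(\hat g_kh)-L(g_kh)|\lesssim\delta$. Since $\pi_k\gtrsim1$, the errors in $\hat\pi_k$, $\hat{\boldsymbol\nu}_k$, and $\hat{\mathbf R}_k$ are $\lesssim\delta$. Solving (2) preserves this bound, because $\|\mathbf a\|\le1$ and the exponent in (2) is bounded. For large enough $C_1$, the total error is at most $\epsilon$.

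The two failure events have total probability at most $\eta$. Step 1 costs $\lesssim1$ operations per sample, and Steps 2–4 operate on matrices of size $\lesssim1$. This gives the stated running time. ∎
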